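\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\kb}{\bar k}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\geom}{\mathrm{geom}}
\DeclareMathOperator{\rk}{Rank}
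\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{On ranks of elliptic curves in towers of rational function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-isotrivial elliptic curve over $\F_q(x)$ has Mordell--Weil groups of unbounded rank over finite separable extensions of the form $\F_q(u)$. This was known for special curves, and in general only for analytic ranks and after enlarging $\F_q$. For a general elliptic curve over $\F_q(t)$ in characteristic $>3$, we also find the rank over $\F_q(t^{1/d})$, $d=q^n+1$, up to an error $O(d^{1/2+\epsilon})$. The main term is $d/2n$ or $0$, according to a parity. No conjecture is assumed.
\end{abstract}

\maketitle

\section{Introduction}

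Let $k=\F_q$ be a finite field of characteristic $p$, let $K=k(t)$, and for $d$ prime to $p$ put $K_d=k(t^{1/d})$. Let $E$ be an elliptic curve over $K$. We always assume that $E$ is \emph{non-isotrivial}, i.e., that $j(E)\notin k$. Let $N$ be the degree of the part of the conductor of $E$ prime to $0$ and $\infty$, plus the Swan conductors at $0$ and $\infty$. When $p>3$, this is the number of points of $\kb^\times$ where the reduction is multiplicative plus twice the number where it is additive.

The parity of $N$ matters because of the following theorem of Ulmer.

\begin{thm}[{\cite[Thms.~4.7 and 1.3]{U07}}]\label{thm:ulmer}
If $N$ is odd and $d=q^n+1$, then
$$\ord_{s=1}L(E/K_d,s)\ge d/2n-O(1).$$
For any non-isotrivial $E$ there is a power $r$ of $q$ such that $\ord_{s=1}L(E/\F_r(u),s)$ is unbounded as $\F_r(u)$ runs through finite extensions of $K$.
\end{thm}

The conjecture of Birch and Swinnerton-Dyer (BSD) predicts that these zeros come from rational points. To our knowledge, this has been confirmed only for special curves, chiefly those whose elliptic surfaces are dominated by products of curves throughout the tower \cite{U02,U07,Berger,CHU}. The best understood example is the Legendre curve $y^2=x(x+1)(x+t)$. By \cite{CHU}, its rank over $K_d$ is $\sum\varphi(e)/l_q(e)$, where $l_q(e)$ is the order of $q$ modulo $e$ and the sum is over the divisors $e>2$ of $d$ modulo which $p$ generates a balanced subgroup. Pomerance and Ulmer \cite{PU} studied these $e$ and deduced that the rank is large on average. For an arbitrary curve, Heegner points give unbounded rank in towers of ring class fields \cite{Breuer}, but the genus grows in those towers.

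In this paper we show that large Mordell--Weil rank is the rule. Our main result (Theorem~\ref{thm:main}) implies that
\begin{quote}
\emph{every non-isotrivial elliptic curve over $\F_q(x)$ has unbounded Mordell--Weil rank over the finite separable extensions of $\F_q(x)$ of the form $\F_q(u)$.}
\end{quote}
This holds in every characteristic, and the constant field is not enlarged. Over $\C(x)$, in contrast, a very general curve of height at least $3$ has no non-zero point over any rational extension \cite{U17}, and every non-isotrivial curve has bounded rank in the Kummer tower \cite{DT}.

We also treat the tower $K_d$ itself when $p>3$. Under mild hypotheses we show that for $d=q^n+1$ the rank of $E(K_d)$ is $d/2n+O(d^{1/2+\epsilon})$ if $N$ is odd and $O(d^{1/2+\epsilon})$ if $N$ is even (Theorem~\ref{thm:kummer}). Under different hypotheses we prove the full BSD conjecture over $K_d$ for a set of primes $d$ along which the rank is unbounded (Theorem~\ref{thm:primes}). The last section is about the average rank.

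The points we produce are Heegner points. Darmon \cite{Darmon} observed that $\F_{q^2}(t^{1/(q+1)})$ is a dihedral extension of $K$, and he related the large ranks in \cite{U02} to the Heegner construction. The necessary Gross--Zagier formula is due to Qiu \cite{Qiu}. It gives a point only when a twisted $L$-function has a \emph{simple} zero, so our task is to prove that the zeros are simple. We do so by averaging over Galois orbits of characters, an idea of Rohrlich \cite{Rohrlich}, within Katz's theory of finite-field Mellin transforms \cite{Katz}. The new ingredients are a determination of Katz's group for general elliptic curves, an evaluation of the averages over the thin family of characters of order dividing $q^n+1$, and a base change which puts any curve in a favorable position. The congruence argument for Theorem~\ref{thm:primes} is in the spirit of the work of Darmon and Tian \cite{DarmonTian} over number fields.

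\section{Ranks and characters}

Fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\C$. Let $\FF$ be the middle extension sheaf on $\Gm$ attached to $H^1(E_{\overline K},\Ql)(1)$. It has rank $2$ and weight $-1$, it is geometrically irreducible, and it carries an alternating pairing with values in $\Ql(1)$. Cohomology is always taken over $\kb$.

Let $e$ be prime to $p$, put $R=q^{l_q(e)}$, and let $\chi$ be a character of $\F_R^\times$ of order $e$. By Kummer theory, $\chi$ gives a faithful character of $\Gal(\F_R(t^{1/e})/\F_R(t))$ and a rank one sheaf $\LL_\chi$ on $\Gm$. Define
$$r_e=\dim\big(E(\F_R(t^{1/e}))\otimes\C\big)^\chi,\qquad r_e^\an=\ord_{s=1}L(E/\F_R(t),\chi,s).$$
The characters of order $e$ are conjugate under $\Gal(\overline\Q/\Q)$, so these numbers depend only on $e$. Grouping the characters of $\mu_d$ into Frobenius orbits gives
\begin{equation}\label{eq:rank}
\rk E(K_d)=\sum_{e\mid d}\frac{\varphi(e)}{l_q(e)}\,r_e,\qquad
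\ord_{s=1}L(E/K_d,s)=\sum_{e\mid d}\frac{\varphi(e)}{l_q(e)}\,r_e^\an.
\end{equation}
The cycle class map is injective and Galois equivariant \cite{Tate}, so $r_e\le r_e^\an$.

The space $H^1_c(\Gm,\FF\otimes\LL_\chi)$ has dimension $N$, and $r_e^\an\le N$. Put
$$P_\chi(T)=\det\big(1-T\Fr_R\mid H^1_c(\Gm,\FF\otimes\LL_\chi)\big).$$
This is an Euler product over the closed points of $\Gm$, so $P_\chi\in\Z[1/p,\mu_e][T]$, and conjugate characters have conjugate polynomials. If $E$ is tame at $0$ and $\infty$ and $e>6$, then the inertia groups at $0$ and $\infty$ have no invariants on $\FF\otimes\LL_\chi$. In that case $L(E/\F_R(t),\chi,s)=P_\chi(R^{1-s})$, so $r_e^\an=\ord_{T=1}P_\chi$.

Our source of points is the following form of Qiu's theorem.

\begin{prop}\label{prop:qiu}
Let $E$ be an elliptic curve over a global function field $F$. Let $L/F$ be a dihedral extension, cyclic over the quadratic subextension $F'$, and let $\chi$ be a character of $\Gal(L/F')$. Suppose that $E$ has multiplicative reduction at a place $v_0$ of $F$ which is inert in $F'$ and unramified in $L$. If $L(E/F',\chi,s)$ has a simple zero at $s=1$, then $(E(L)\otimes\C)^\chi\ne0$.
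\end{prop}

\begin{proof}
The transfer from a dihedral group to its cyclic subgroup of index $2$ is trivial, so $\chi$ is trivial on the ideles of $F$. Let $\Sigma$ be the set of places $v$ of $F$ at which the local root number of $E_{F'}\otimes\chi$ differs from $\chi_v(-1)$. The global root number is $-1$, so $|\Sigma|$ is odd. At $v_0$ the character $\chi$ is trivial and $E_{F'}$ is split multiplicative. Hence $v_0\in\Sigma$.

Take the incoherent quaternion algebra ramified at $\Sigma$, with $v_0$ as the place at infinity. Then $E$ is parametrized by the associated modular curves \cite[\S1.2]{Qiu}. By \cite[Thm.~1.2.1]{Qiu}, the height pairing of the $\chi$- and $\chi^{-1}$-components of the CM points on $E$ is a non-zero constant times $L'(E/F',\chi,1)$ times a product of local toric integrals. By the choice of $\Sigma$ and the theorem of Tunnell and Saito, this product is non-zero for suitable parametrizations; see \cite[\S1.3]{Qiu}. So both components are non-zero. They are eigenvectors for $\Gal(F'^{\rm ab}/F')$, so they lie in $E(L)\otimes\C$.
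\end{proof}

\begin{cor}\label{cor:points}
Suppose $e>2$ and $r_e^\an=1$. Then $r_e=1$ in each of the following cases.
\begin{enumerate}
\item Some power of $q$ is $-1$ modulo $e$, and $E$ has multiplicative reduction at a place of odd degree other than $0$ and $\infty$.
\item The order $l_q(e)$ is odd, and $E$ comes from a curve over $k(t+1/t)$ which has multiplicative reduction at a place inert in $K$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply the proposition with $L=\F_R(t^{1/e})$ and $F'=\F_R(t)$. In case (1) we have $R=Q^2$ with $Q\equiv-1\pmod e$, and we take $F=\F_Q(t)$. In case (2) we take $F=\F_R(t+1/t)$. In both cases $L/F$ is dihedral, and any place of $F$ above the given one serves as $v_0$.
\end{proof}

When $p>3$ and $N$ is odd, the number of multiplicative points in $\kb^\times$ is odd, so there is a place as in (1). If moreover $e>6$ and some power of $q$ is $-1$ modulo $e$, then
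\begin{equation}\label{eq:forced}
r_e^\an\ge1
\end{equation}
by \cite[Thm.~4.5]{U07}.

We will compute $r_e^\an$ for those divisors $e$ of $Q\pm1$, $Q=q^n$, which satisfy
\begin{equation}\label{eq:large}
\varphi(e)>c\,2^{\omega(e)}Q^{1/2}.
\end{equation}
Here $\omega(e)$ is the number of primes dividing $e$, and $c\ge6$ is a constant depending on $E$. Note that if $e\mid Q+1$, then either $l_q(e)=2n$ or $e\le Q^{1/3}+1$. If $e\mid Q-1$, then either $l_q(e)=n$ or $e<Q^{1/2}$. So \eqref{eq:large} forces $l_q(e)=2n$ or $n$ respectively. Also, by the divisor bound, the divisors of $Q\pm1$ which fail \eqref{eq:large} contribute $O(Q^{1/2+\epsilon})$ to the sums in \eqref{eq:rank}.

\begin{lemma}\label{lemma:average}
Let $C$ be a cyclic group of order at most $Q+1$. Let $S:C\to\C$ satisfy $S(1)=m+O(Q^{-1/2})$ and $S(y)=O(Q^{-1/2})$ for $y\ne1$. If $e$ divides $|C|$, then the average of $\sum_y\chi(y)S(y)$ over the characters $\chi$ of $C$ of order $e$ is $m+O(2^{\omega(e)}Q^{1/2}/\varphi(e))$.
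\end{lemma}

\begin{proof}
For $f\mid e$, the sum over all $\chi$ with $\chi^f=1$ is $f\sum_{y\in C^f}S(y)=fm+O(Q^{1/2})$. Now apply M\"obius inversion.
\end{proof}

\section{The convolution group of an elliptic curve}

Call $E$ \emph{primitive} if it is not isogenous over $\kb(t)$ to its pullback under any map $t\mapsto at$ with $a\ne1$. Call $E$ \emph{reciprocal} if it is isogenous over $\kb(t)$ to its pullback under some map $t\mapsto a/t$. By the isogeny theorem of Zarhin and Mori \cite[Ch.~XII]{MB}, we may replace isogeny of curves here by geometric isomorphism of the sheaves $\FF$. For example, $E$ is primitive and not reciprocal if no such map preserves its set of bad points in $\kb^\times$.

The perverse sheaf $M=\FF[1]$ is pure of weight $0$ and isomorphic to its Verdier dual $DM$. We recall what we need from \cite{Katz}.

\smallskip
(a) \cite[Chs.~2--6, 8]{Katz} Under middle multiplicative convolution $*$, the object $M$ generates a Tannakian category $\langle M\rangle$ of semisimple perverse sheaves of weight $0$ on $\Gm/k$. The dimension of an object $\A$ is its Euler characteristic, and its dual $\A^\vee$ is the pullback of $D\A$ under $t\mapsto1/t$. Thus $M$ corresponds to an $N$-dimensional representation $V$ of a reductive group $G$. Working over $\kb$ gives a normal subgroup $G_\geom$. Convolution with the skyscraper sheaf $\delta_a$ is translation by $a$. An object is punctual if and only if $G_\geom$ acts on it through a finite group.

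\smallskip
(b) \cite[Chs.~3--5]{Katz} For each power $R$ of $q$ and each character $\chi$ of $\F_R^\times$, the functor $\A\mapsto H^0(\mathbb A^1,j_!(\A\otimes\LL_\chi))$ is a fiber functor, where $j:\Gm\to\mathbb A^1$ is the inclusion. So $\Fr_R$ defines an element $F_\chi\in G$, up to conjugacy. If inertia at $0$ and $\infty$ has no invariants on $\FF\otimes\LL_\chi$, then this functor is $H^0_c(\Gm,\A\otimes\LL_\chi)$. In that case $P_\chi(T)=\det(1-TF_\chi\mid V)$ and
\begin{equation}\label{eq:trace}
\tr(F_\chi\mid\A)=\sum_{x\in\F_R^\times}\chi(x)\,t_\A(x),
\end{equation}
where $t_\A$ is the trace function of $\A$ over $\F_R$.

\smallskip
(c) \cite[Thm.~16.1]{Katz} Suppose the unipotent Jordan blocks of the local monodromy of $\A\otimes\LL_\chi$ have sizes $a_1,a_2,\dots$ at $0$ and $b_1,b_2,\dots$ at $\infty$. Then the non-zero weights of $F_\chi$ on $\A$ are $-a_1,-a_2,\dots$ and $b_1,b_2,\dots$.

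\smallskip
(d) \cite[Cor.~8.3]{Katz} If $E$ is primitive, then the identity component $G_\geom^0$ acts irreducibly on $V$.

\smallskip
Let $\g$ be the derived algebra of the Lie algebra of $G_\geom$. The result of this section is the following.

\begin{thm}\label{thm:group}
Suppose that $E$ is primitive and tame at $0$ and $\infty$, and that $N\ge10$ or $N\in\{3,5,7\}$. Then $\g$ is $\fsl(V)$, $\fso(V)$ or $\fsp(V)$, or else $N=7$ and $\g$ has type $G_2$. If $N\ge10$ and $E$ is not reciprocal, then $\g=\fsl(V)$.
\end{thm}

Say that $h\in\End(V)$ is \emph{small} if it is diagonalizable with integer eigenvalues, the positive ones having sum at most $2$ and the negative ones having sum at least $-2$. Eigenvalues are counted with multiplicity.

\begin{lemma}\label{lemma:lie}
Let $\g\subset\End(V)$ be a semisimple Lie algebra acting irreducibly, with $N=\dim V$ as in Theorem~\ref{thm:group}. Suppose that $\g$ is normalized by a small $h\ne0$. Then either $\g$ is one of the algebras listed in the theorem, or
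$$V=V'\otimes V'',\qquad \dim V'=2,\qquad \g=\fsl(V')\oplus\g'',\qquad h=1\otimes h'',$$
where $\g''$ is simple and $N\ge10$.
\end{lemma}

\begin{proof}
By Schur's lemma, $h$ is an element of $\g$ plus a scalar. It has at most four non-zero eigenvalues, each of multiplicity at most $2$, so it is not scalar.

Suppose first that $\g$ is not simple. Then $N$ is composite, so $N\ge10$. Any splitting of $\g$ gives $V=V'\otimes V''$ and $h=h'\otimes1+1\otimes h''$, where $a=\dim V'$ and $b=\dim V''$ satisfy $2\le a\le b$. The eigenvalues of $h$ form an $a\times b$ array $x_i+y_j$. If $x_1\ne x_2$, then every column has a non-zero entry in the first two rows. This forces $b=4$, $a\ge3$, and the third row to vanish. But then $h''$ is scalar and $h$ has a non-zero eigenvalue of multiplicity at least $4$, which is impossible. So $h'$ is scalar, and considering a non-zero eigenvalue gives $a=2$. If $\g''$ were not simple, regrouping would give a splitting with $a,b\ge3$. Thus we are in the second case of the lemma.

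Now suppose that $\g$ is simple. Choose a Cartan subalgebra and positive roots so that $h$ is dominant. Let $\lambda$ be the highest weight of $V$, let $\alpha$ be the highest root, and let $e_\alpha$ be a root vector. Then $\alpha(h)$ is a positive integer. We claim that $e_\alpha$ has rank at most $2$ on $V$.

Suppose $\alpha(h)\ge2$. Decompose $V$ into $h$-stable irreducible modules for the $\fsl_2$ of $\alpha$. A module of dimension $r+1$ contributes $r$ to the rank of $e_\alpha$, and at least $2r$ to the sum of the absolute values of the eigenvalues of $h$. That sum is at most $4$, so the claim holds.

Suppose $\alpha(h)=1$. Then exactly one simple root $\gamma$ is non-zero on $h$, and it has coefficient $1$ in $\alpha$. The eigenvalues of $h$ are consecutive integers, so they lie in $\{-1,0,1\}$. The claim is clear unless both $1$ and $-1$ occur and one of them has multiplicity $2$. In that case, replacing $h$ by $-h$ if necessary, we may suppose that the top eigenspace has dimension $2$. This space is an irreducible module for the centralizer of $h$. So deleting $\gamma$ from the Dynkin diagram leaves an isolated node $\beta$, and $\lambda=\omega_\beta+m\omega_\gamma$ for some $m\ge0$. This happens only for $\fso_5$ with $\gamma$ long, and for $\fsl_n$ with $(\beta,\gamma)$ the first two nodes from one end. The difference between the extreme eigenvalues of $h$ is additive in $\lambda$. It equals $1+2m$ in the first case and $1+m\min(2,n-2)$ in the second. Since it must equal $2$, we get $n=3$, $m=1$ and $N=8$, which is excluded. This proves the claim.

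It follows that, apart from trivial summands, $V$ restricted to the $\fsl_2$ of $\alpha$ is either irreducible of dimension $2$ or $3$, or a sum of two $2$-dimensional modules. In the first case $\g$ contains $\mathrm{diag}(1,0,\dots,0,-1)$, and so $\g$ is $\fsl(V)$, $\fso(V)$ or $\fsp(V)$ by \cite[Thm.~1.2]{ESDE}. In the second case $\lambda(\alpha^\vee)=1$, so $\lambda$ is a fundamental weight $\omega_\beta$. The top eigenspace of $\alpha^\vee$ has dimension $2$, so $\beta$ is an isolated node in the diagram of simple roots orthogonal to $\alpha$. The extended Dynkin diagrams show that $V$ is then the standard representation of an orthogonal algebra, the $7$-dimensional representation of $G_2$, or a spin representation of dimension $8$. The last is excluded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
By (d), $\g$ acts irreducibly. Let $h_\chi$ be the operator which multiplies each generalized eigenspace of $F_\chi$ by its weight. Every multiplicative relation among the eigenvalues gives an additive relation among the weights, so $h_\chi$ lies in the Lie algebra of $G$. In particular it normalizes $\g$. By (c), $h_\chi$ is small, since $\FF$ has rank $2$. Since $\FF$ is tame at $0$, some $h_\chi$ is non-zero. So Lemma~\ref{lemma:lie} applies, and we must rule out its second case.

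In that case every $h_\chi$ has the form $1\otimes h''$. Its eigenvalues have even multiplicity, so by (c) the inertia groups at $0$ and $\infty$ act on $\FF$ by scalars. These scalars are $\pm1$, as $\det\FF$ is geometrically trivial.

We now show that $M*M^\vee$ is tame at $0$. For general $x$, its stalk at $x$ has weight $-1$ and is a quotient of $H^1_c(\Gm,\FF(y)\otimes\FF(y/x))$, where $y$ is the coordinate on $\Gm$. This space has dimension $4N$ by the Euler characteristic formula. The sheaf $\FF(y)\otimes\FF(y/x)$ is unramified at $0$ and $\infty$, and its stalks there give a subspace of dimension $8$ and weight $-2$. So $M*M^\vee$ has generic rank at most $4N-8$.

On the other hand, by (c), the dimension of its tame part at $0$ is the sum of the absolute values of the negative eigenvalues of $h_\chi$ on $\End(V)$, added over the geometrically distinct $\LL_\chi$. If the scalar characters at $0$ and $\infty$ agree, one $h_\chi$ is non-zero, with non-zero eigenvalues $1,1,-1,-1$ on $V$. Otherwise two are, with non-zero eigenvalues $1,1$ and $-1,-1$. In both cases the sum is $4N-8$. So $M*M^\vee$ is tame at $0$.

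The ideal $\fsl(V')$ is stable under $G$, because $\g''$ is simple and $\dim V''>2$. It corresponds to a summand $\A$ of $M*M^\vee$ on which every $h_\chi$ vanishes. By (c), $\A$ has no tame part at $0$. So $\A$ has generic rank $0$ and is punctual. This contradicts (a), since $\g$ acts non-trivially on $\fsl(V')$.

Finally, suppose that $N\ge10$ and that $\g$ is $\fso(V)$ or $\fsp(V)$. Then $M\cong M^\vee*\A$ for some $\A$ of dimension $1$. If $h_\chi$ acts on $\A$ by $m$, then its eigenvalues on $V$ are symmetric about $m/2$. The eigenvalue $0$ has multiplicity at least $N-4>N/2$, so $m=0$. By (c), $\A$ has no tame part at $0$ or $\infty$. If $\A$ were not punctual, its Swan conductors at both points would be positive and its dimension would be at least $2$. So $\A$ is geometrically some $\delta_a$, and $E$ is reciprocal.
\end{proof}

\section{Ranks in the Kummer tower}

In this section $p>3$, so $E$ is tame everywhere. We prove two results.

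\begin{thm}\label{thm:kummer}
Let $E$ be primitive. Suppose either that $N$ is odd and $N\ne9$, in which case put $\kappa=1$, or that $N\ge10$ is even and $E$ is not reciprocal, in which case put $\kappa=0$. Then there is a constant $c=c(E)$ such that $r_e=r_e^\an=\kappa$ whenever $e$ divides $Q+1=q^n+1$ and satisfies \eqref{eq:large}. Consequently, for $d=q^n+1$ and every $\epsilon>0$,
$$\rk E(K_d)=\kappa\,\frac d{2n}+O_{E,\epsilon}(d^{1/2+\epsilon}),$$
and the same formula holds for $\ord_{s=1}L(E/K_d,s)$.
\end{thm}

\begin{thm}\label{thm:primes}
Suppose that $E$ has multiplicative reduction at one of $0,\infty$, and good ordinary or additive reduction at the other. Suppose also that $L(E/\F_r(t),1)\ne0$ for every power $r$ of $q$. Then for every $B$ there is a set of primes $d$ of positive lower density for which the full BSD conjecture holds for $E$ over $K_d$ and
$$\rk E(K_d)=\frac{d-1}{l_q(d)}>B.$$
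\end{thm}

The characters in Theorem~\ref{thm:kummer} are the characters of $\F_{Q^2}^\times/\F_Q^\times$. There are only $Q+1$ of them among the $Q^2-1$ characters of $\F_{Q^2}^\times$, so the equidistribution theorem of \cite{Katz} does not apply. Their averages turn out to be Frobenius--Schur indicators, and we first determine the signs.

Say that a perverse sheaf $\A$ on $\Gm/k$ is \emph{symmetric} if there is a symmetric pairing from $\A\otimes\A$ to the dualizing complex which induces an isomorphism $\A\cong D\A$. When $\A=\GG[1]$ with $\GG$ a middle extension, this means that $\GG$ has a non-degenerate \emph{alternating} pairing with values in $\Ql(1)$ on the open set where it is lisse. Thus $M$ is symmetric. Let $M_i$ be the object of $\langle M\rangle$ corresponding to $\Lambda^iV$.

\begin{lemma}\label{lemma:symmetric}
Each $M_i$ is symmetric.
\end{lemma}

\begin{proof}
This is clear for $M_0=\delta_1$, so let $i\ge1$. The pairing on $M$ induces a symmetric perfect pairing on $M^{\boxtimes i}$, invariant under the symmetric group $S_i$. Let $\pi:\Gm^i\to\Gm$ be the product map. We get a symmetric $S_i$-invariant pairing on $\pi_!M^{\boxtimes i}$, whose adjoint is the natural map
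$$\pi_!M^{\boxtimes i}\to\pi_*M^{\boxtimes i}\cong D\pi_!M^{\boxtimes i}.$$
This is a map of perverse sheaves with image the middle convolution power $M^{*i}$. So the pairing descends to a perfect one on $M^{*i}$. Being $S_i$-invariant, it remains perfect on the summand where $S_i$ acts by the sign character, and this summand is $M_i$.
\end{proof}

\begin{prop}\label{prop:indicator}
Let $\A$ be a symmetric object of $\langle M\rangle$ on which $G_\geom^0$ acts irreducibly, and let $t_\A$ be its trace function over $\F_{Q^2}$. Then for $y\in\F_{Q^2}^\times$,
$$\sum_{x\in\F_Q^\times}t_\A(xy)=\begin{cases}1+O(Q^{-1/2})&\text{if $y\in\F_Q$,}\\ O(Q^{-1/2})&\text{otherwise,}\end{cases}$$
with implied constants depending only on $\A$.
\end{prop}

\begin{proof}
If $\A$ is punctual, it is supported at one point $a\in k^\times$, with one-dimensional stalk. By self-duality $\Fr_q$ acts by $\pm1$, so $t_\A(a)=1$ and the result is clear.

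Otherwise $\A=\GG[1]$, with $\GG$ a geometrically irreducible middle extension of weight $-1$. Then $t_\A(x)=O(Q^{-1})$ for all $x$, so we may ignore the singular points.

If $y\in\F_Q$, we may take $y=1$. Writing $\Fr_x$ for the Frobenius over $\F_Q$ at $x$, we have
$$t_\A(x)=-\tr(\Fr_x^2\mid\GG)=\tr(\Fr_x\mid\Lambda^2\GG)-\tr(\Fr_x\mid\Sym^2\GG).$$
Since $\GG$ is geometrically irreducible and has an alternating pairing, the geometric coinvariants of $\Lambda^2\GG$ are $\Ql(1)$ and those of $\Sym^2\GG$ vanish. So $H^2_c$ contributes $1$ to the sum over $x$. Both sheaves have weight $-2$, so by Deligne's theorem \cite{WeilII}, $H^1_c$ contributes $O(Q^{-1/2})$.

If $y\notin\F_Q$, let $\mathcal H$ be the tensor induction of $\GG(xy)$ from $\F_{Q^2}$ to $\F_Q$. It is a lisse sheaf of weight $-2$ on an open subset of $\Gm/\F_Q$. Its trace at $x\in\F_Q$ is $-t_\A(xy)$, and geometrically it is $\GG(xy)\otimes\GG(xy^Q)$. The Betti numbers of $\mathcal H$ are bounded independently of $y$ and $Q$, so it suffices to show that $H^2_c$ vanishes. If it does not, then $\A*\delta_a\cong\A$ geometrically, where $a=y^{Q-1}\ne1$. Then $\delta_a$ is a summand of $\A*\A^\vee$, hence a non-trivial character of $G_\geom/G_\geom^0$. But the isomorphism $\A*\delta_a\cong\A$ commutes with $G_\geom^0$, so it is a scalar by Schur's lemma. This makes the character trivial, a contradiction.
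\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kummer}]
Let $m_i$ be the number of irreducible constituents of $\Lambda^iV$ under $\g$. If $N=1$, or $\g=\fsl(V)$, or $N$ is odd and $\g=\fso(V)$, then $m_i=1$ for $0\le i\le N$. By Theorem~\ref{thm:group}, the only other possibility is $G_2$. There the dimensions of the constituents for $i=0,1,2,3$ are $1$; $7$; $7,14$; $1,7,27$, and $\Lambda^{7-i}V\cong\Lambda^iV$.

In every case the constituents of $\Lambda^iV$ have distinct dimensions. So each is stable under $G$ and defines a summand of $M_i$. Verdier duality preserves dimensions, so Lemma~\ref{lemma:symmetric} shows that each of these summands is symmetric. Thus Proposition~\ref{prop:indicator} applies to all of them.

Let $e\mid Q+1$ satisfy \eqref{eq:large}, so that $R=Q^2$. We have $P_\chi(T)=\sum_i\tr(F_\chi\mid M_i)(-T)^i$. By \eqref{eq:trace} and Lemma~\ref{lemma:average} with $C=\F_{Q^2}^\times/\F_Q^\times$, we get, coefficient by coefficient,
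$$\frac1{\varphi(e)}\sum_{\chi\text{ of order }e}P_\chi(T)=P(T)+O(1/c),\qquad P(T)=\sum_{i=0}^Nm_i(-T)^i.$$
If $N$ is even, then $P(1)=1$. If $N$ is odd and every $m_i$ is $1$, then $P'(1)=-(N+1)/2$. For $G_2$ we have
$$P(T)=1-T+2T^2-3T^3+3T^4-2T^5+T^6-T^7,\qquad P'(1)=-5.$$
So if $c$ is large enough, some $\chi$ of order $e$ has $\ord_{T=1}P_\chi\le\kappa$. That is, $r_e^\an\le\kappa$.

If $\kappa=0$, this gives $r_e=r_e^\an=0$. If $\kappa=1$, then $r_e^\an=1$ by \eqref{eq:forced}, and $r_e=1$ by Corollary~\ref{cor:points}. The formulas for $K_d$ follow from \eqref{eq:rank} and the remarks after \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Let $\alpha_1,\dots,\alpha_N$ be the eigenvalues of $\Fr_q$ on $H^1_c(\Gm,\FF)$. They come from the inertia invariants of $\FF$ at $0$ and $\infty$, and from $H^1$ of its middle extension to $\PP^1$. The multiplicative place gives $\alpha_1=\pm q^{-1}$. The other place gives nothing, or two eigenvalues of an ordinary elliptic curve divided by $q$. The remaining eigenvalues have absolute value $1$, and by hypothesis none is a root of unity. By the functional equation they come in pairs. Thus $N$ is odd, and for $i\ge2$ the numbers $\alpha_i$ and $q$ are multiplicatively independent.

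Let $m>\max(B,N)$ be a large odd prime, and put $H=\Q(\alpha_1,\dots,\alpha_N,\mu_m,q^{1/m})$. By Kummer theory, no $\alpha_i$ with $i\ge2$ is an $m$-th power in $H$. Choose $a$ so that $q$ is not a $2^a$-th power in $H'=H(\mu_{2^a})$. The Galois group of $H'(\alpha_2^{1/m},\dots,\alpha_N^{1/m})/H'$ is a vector space over $\F_m$, and it is not the union of $N-1$ hyperplanes. Moreover this extension is linearly disjoint from $H'(q^{1/2^a})/H'$. By the Chebotarev theorem, there is a set of degree one primes $\mathfrak d$ of $H'$, of positive density, modulo which $q$ is not a $2^a$-th power and no $\alpha_i$ with $i\ge2$ is an $m$-th power.

Let $d$ be the rational prime below such a $\mathfrak d$, assumed large, and let $l=l_q(d)$. Then $l$ is even, since an element of odd order is a $2^a$-th power. Also $l$ divides $(d-1)/m$, so $\alpha_i^l\not\equiv1\pmod{\mathfrak d}$ for $i\ge2$. If $\chi$ has order $d$, its values are congruent to $1$ modulo any prime above $\mathfrak d$. Comparing Euler products gives
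$$P_\chi(T)\equiv\prod_{i=1}^N(1-\alpha_i^lT)$$
modulo that prime. Hence $r_d^\an\le1$. Since $q^{l/2}\equiv-1\pmod d$, we get $r_d=r_d^\an=1$ from \eqref{eq:forced} and Corollary~\ref{cor:points}.

By hypothesis $r_1=r_1^\an=0$. So both sums in \eqref{eq:rank} equal $(d-1)/l\ge m$. Equality of the two ranks implies the rest of the BSD conjecture \cite{Tate,KT}.
\end{proof}

\section{Ranks over rational extensions}

We return to arbitrary $p$ and prove the main result.

\begin{thm}\label{thm:main}
Let $E$ be any non-isotrivial elliptic curve over $k(x)$. There is a finite separable extension $K=k(t)$ of $k(x)$ such that, for odd $n$, $d=(q^n-1)/(q-1)$, and every $\epsilon>0$,
$$\rk E(k(t^{1/d}))=\frac dn+O_{E,\epsilon}(d^{1/2+\epsilon}).$$
The same formula holds for the analytic rank.
\end{thm}

Here are two immediate consequences. First, every non-isotrivial elliptic surface with a section over $\PP^1_k$ contains infinitely many rational curves. Indeed, a point of $E(k(u))$ gives a rational curve on the surface, and each curve accounts for only finitely many points. Second, any level structure which occurs on one non-isotrivial curve over $k(x)$ occurs on curves of arbitrarily large rank. For example, if $p>3$ there are non-isotrivial curves over $\F_p(u)$ of arbitrarily large rank with a point of order $12$.

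A curve may have even $N$ after every rational base change. This happens when $p>3$ and all the poles of $j$ have even degree. So we cannot rely on Theorem~\ref{thm:kummer}, and we use the second case of Corollary~\ref{cor:points} instead. Put $v=t+1/t$. Consider the following conditions on a curve $E$ over $k(v)$:
\begin{enumerate}
\item[(i)] over $K$, it is primitive and tame at $0$ and $\infty$, and $N\ge10$;
\item[(ii)] it has multiplicative reduction at a place of $k(v)$ which is inert in $K$;
\item[(iii)] the root number $w(E/K)$ is $-1$.
\end{enumerate}

\begin{prop}\label{prop:dihedral}
Assume \textup{(i)--(iii)}. There is a constant $c=c(E)$ such that $r_e=r_e^\an=1$ whenever $n$ and $e$ are odd, and $e$ divides $Q-1=q^n-1$ and satisfies \eqref{eq:large}.
\end{prop}

\begin{proof}
Since $\FF$ is invariant under $t\mapsto1/t$, we have $M\cong M^\vee$. So $G$ lies in an orthogonal or symplectic group, and $M_N*M_N\cong\delta_1$. By (a), $M_N$ is supported at one point $a=\pm1$, and $\Fr_q$ acts on its stalk by a sign $\sigma$.

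We compute $\sigma$ with the fiber functor in (b) for the trivial character of $k^\times$. Its value on $M$ has a filtration with three graded pieces. They are $\FF^{I_0}$, the group $H^1$ of the middle extension of $\FF$ to $\PP^1$, and $H^1(I_\infty,\FF)$, where $I_0$ and $I_\infty$ are the inertia groups. The third piece is dual to $\FF^{I_\infty}\cong\FF^{I_0}$, and the determinant of $-\Fr_q$ on the second is $w(E/K)$. Hence $(-1)^N\sigma=w(E/K)=-1$.

Let $\chi$ be a character of $\F_Q^\times$ of order $e$. As $n$ and $e$ are odd,
$$\det(-F_\chi\mid V)=(-1)^N\sigma^n\chi(a)=-1.$$
So $G$ is not contained in a symplectic group, $F_\chi$ is orthogonal, and $P_\chi(1)=0$. By Theorem~\ref{thm:group}, $\g=\fso(V)$.

For $0<i<N$ there are no $\g$-invariants in $\Lambda^iV$, so $M_i$ has no punctual summand. Its trace function over $\F_Q$ is therefore $O(Q^{-1/2})$ everywhere. By \eqref{eq:trace} and Lemma~\ref{lemma:average} with $C=\F_Q^\times$, the average of $P_\chi(T)$ over the characters of order $e$ is $1-T^N+O(1/c)$. If $c$ is large, then $P_\chi'(1)\ne0$ for some $\chi$, and so $r_e^\an=1$. Corollary~\ref{cor:points} gives $r_e=1$.
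\end{proof}

It remains to arrange (i)--(iii) by a base change. We begin with the local conditions.

\begin{lemma}\label{lemma:local}
After replacing $k(x)$ by a finite separable extension $k(x')$, we may assume that $E$ is semistable at $\infty$ and has multiplicative reduction at some finite place.
\end{lemma}

\begin{proof}
The curve becomes semistable over a totally ramified separable extension of $k((1/x))$. To see this, take a finite Galois extension over which it is semistable, enlarge it by an unramified extension so that a Frobenius lift generates a complement to inertia, and pass to the fixed field of that lift. Identify this field with $k((1/x'))$, and let $\xi_\infty$ be the image of $x$ in it.

At a pole of $j$, the curve becomes multiplicative over a finite extension of the completion. Embed that extension in the completion of $k(x')$ at a finite place of suitable degree, and let $\xi$ be the image of $x$.

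By weak approximation, choose $f\in k(x')$ close to $\xi_\infty$ and to $\xi$, and put $x=f(x')$. Good and multiplicative reduction are open conditions on Weierstrass coefficients, so the reduction types are as required. The extension is separable because $\xi_\infty$ is not a $p$-th power, which is also an open condition.
\end{proof}

\begin{prop}\label{prop:basechange}
Let $E/k(x)$ be as in Lemma~\ref{lemma:local}. There is a separable $f\in k(v)$ such that the pullback of $E$ under $x=f(v)$ satisfies \textup{(i)--(iii)}.
\end{prop}

\begin{proof}
We identify finite places with monic irreducible polynomials. Let $b(x)$ be a finite place of multiplicative reduction, and let $\nu(x)$ be the finite part of the conductor. Let $\eta$ be the quadratic character of $K/k(v)$. The place $v=\infty$ splits, and in every characteristic the conductor of $\eta$ is $v^2-4$. Fix a prime $m\ge17$ different from $p$ which does not divide the order of any pole of $j$.

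Let $D\ge5$ be a large multiple of $\deg b$, and let $\theta\in\kb^\times$ have order $q^D+1$. Let $y_0$ be the minimal polynomial of $\theta+1/\theta$ over $k$. It has degree $D$ and is inert in $K$. The points of $\Gm$ above it form the set $Z$ of the $2D$ conjugates of $\theta$.

We claim that $aZ\ne Z$ for $a\ne1$. Otherwise $a^{2D}=1$ and $a=\theta^{q^i-1}$ with $0<i<2D$, so $q^D+1$ divides $2D(q^i-1)$. The order of $q$ modulo $\gcd(q^D+1,q^i-1)$ is less than $2D$, so this gcd is at most $q^{D/3}+1$. For large $D$ this is a contradiction.

\smallskip
\emph{Construction of $f$.} By Hensel's lemma there is $\beta\in k[v]$ with $b(\beta)\equiv0\pmod{y_0^{2m+1}}$. Put $f_0=\beta+y_0^{2m}$, so that $b(f_0)$ vanishes to order exactly $2m$ at $y_0$. Adding $vy_0^{2mp}$ if necessary, we may assume $f_0'\ne0$. Let $B$ be a monic squarefree polynomial, prime to $y_0$, which is divisible by every other prime factor of $(v^2-4)f_0'$. Choose $g\in k[v]$ with
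$$g\equiv0\pmod{y_0^{2m}},\qquad g\equiv1\pmod B,\qquad \deg g>\deg B+\deg f_0,$$
and put
$$f=f_0+(g/B)^p.$$
Then $f'=f_0'$, so $f$ is separable. It has a pole at $\infty$, and its other poles are at the primes of $B$ and have order $p$. It maps $y_0$ to $b$ with ramification index $2m$. Away from $y_0$ and the poles it is unramified.

\smallskip
\emph{Conditions \textup{(i)} and \textup{(ii)}.} The pullback is multiplicative at $y_0$, which gives (ii) and $N\ge2D\ge10$. It is semistable at $v=\infty$, hence tame at $t=0$ and $t=\infty$.

At points of $\Gm$ outside $Z$, the map $t\mapsto x$ has ramification index $1$, $p$ or $2p$. So $Z$ is exactly the set of multiplicative points of $\Gm$ at which $m$ divides the order of the pole of $j$. By the theory of the Tate curve, these are the multiplicative points at which $E[m]$ is unramified. Since $X_0(m)$ has positive genus, $E[m]$ is an irreducible Galois module over $\kb(t)$. Hence any curve isogenous to $E$ over $\kb(t)$ has the same $m$-torsion module, and so the same set $Z$. By the claim above, $E$ is primitive over $K$.

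\smallskip
\emph{Condition \textup{(iii)}.} Let $y$ be a place of $k(v)$ which is unramified in $K$, and let $a_y$ be the exponent of the conductor of the pullback at $y$. The product of the local root numbers of $E/K$ above $y$ is $\eta(y)^{a_y}$, by the standard formulas for induction and unramified twists \cite{Deligne}. In particular $v=\infty$ contributes $1$.

Put $\nu^*=B^{p\deg\nu}\nu(f)\in k[v]$. For $y\nmid B$ finite we have $a_y=\ord_y\nu^*$, except that $a_{y_0}=1$ while $\ord_{y_0}\nu^*=2m$. Since $B^pf\equiv1\pmod{B^p}$ and $\nu$ is monic, we have $\nu^*\equiv1\pmod{B^p}$. As $v^2-4$ divides $B^p$, reciprocity gives $\eta(\nu^*)=1$. Therefore
$$w(E/K)=\eta(y_0)^{1-2m}\,w_B=-w_B,$$
where $w_B$ is the product of the local root numbers above the primes of $B$.

If $E$ has good reduction at $x=\infty$, then $w_B=1$ and we are done. Otherwise the reduction there is multiplicative, and
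$$w_B=w_0\prod_{y\mid B,\ y\,\nmid\,v^2-4}\eta(y).$$
Here $w_0$ is the contribution of the places $t=\pm1$. It does not depend on $B$ or $g$, since these places have degree $1$ and lie above $x=\infty$. Multiplying $B$ by one more inert prime if necessary, before choosing $g$, we get $w_B=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lemma:local} and Proposition~\ref{prop:basechange}, there is a finite separable extension $k(v)$ of $k(x)$ over which $E$ satisfies (i)--(iii). The extension $K/k(v)$ is separable too. For odd $n$, the integer $d=1+q+\dots+q^{n-1}$ is odd. By Proposition~\ref{prop:dihedral}, every divisor $e$ of $d$ satisfying \eqref{eq:large} contributes exactly $\varphi(e)/n$ to each sum in \eqref{eq:rank}. The other divisors contribute $O(d^{1/2+\epsilon})$ in all. Since $\sum_{e\mid d}\varphi(e)=d$, the theorem follows.
\end{proof}

\section{The average order of the rank}

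For the Legendre curve, Pomerance and Ulmer \cite{PU} showed that the average of $\rk E(K_d)$ over $d\le X$ exceeds $X^{1/2}$ for large $X$. Their argument uses divisors $e$ of $q^n+1$ which are much smaller than \eqref{eq:large} allows, and we do not know how to treat these for a general curve. We can show that the average grows faster than any power of $\log X$.

\begin{thm}\label{thm:average}
Let $p>3$, and let $E$ be primitive with $N$ odd and $N\ne9$. For every $\delta<\log2$ and all sufficiently large $X$,
$$\frac1X\sum_{d\le X,\ p\,\nmid\,d}\rk E(K_d)\ge\exp\left((\log X)^{\delta/\log\log\log X}\right).$$
\end{thm}

\begin{proof}
Let $m=3\cdot5\cdot7\cdots$ be the largest product of initial odd primes with $q^{3m}+1\le X$. By the prime number theorem, its number of divisors is
$$\tau(m)=(\log X)^{(\log2+o(1))/\log\log\log X}.$$
Put $n=3m$ and $Q=q^n$. For each divisor $f$ of $q^m+1$, the integer $e=(Q+1)/f$ is at least $Q^{2/3}/2$, so it satisfies \eqref{eq:large} when $X$ is large. By Theorem~\ref{thm:kummer}, $r_e=1$.

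At least $X/4e$ multiples of $e$ up to $X$ are prime to $p$. So by \eqref{eq:rank}, each such $e$ contributes at least $\varphi(e)/(8ne)\gg(\log X)^{-2}$ to the average. By Zsigmondy's theorem, $q^m+1$ has at least $\tau(m)-1$ distinct prime factors. Hence there are at least $2^{\tau(m)-1}$ choices of $f$, and the result follows.
\end{proof}

\end{document}
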